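\documentclass[reqno,12pt]{amsart}
\usepackage{amsmath,amsthm,amssymb}
\usepackage[margin=1.1in]{geometry}
\usepackage{hyperref}

\newcommand{\bbC}{\mathbb{C}}
\newcommand{\bbE}{\mathbb{E}}
\newcommand{\bbR}{\mathbb{R}}
\newcommand{\bbZ}{\mathbb{Z}}
\newcommand{\calB}{\mathcal{B}}
\newcommand{\calC}{\mathcal{C}}
\newcommand{\calE}{\mathcal{E}}
\newcommand{\calG}{\mathcal{G}}
\newcommand{\calL}{\mathcal{L}}
\newcommand{\calN}{\mathcal{N}}
\newcommand{\calO}{\mathcal{O}}
\newcommand{\calT}{\mathcal{T}}
\newcommand{\jap}[1]{\langle #1\rangle}
\DeclareMathOperator{\Ima}{Im}
\DeclareMathOperator{\Rea}{Re}
\DeclareMathOperator{\Tr}{Tr}
\numberwithin{equation}{section}
\allowdisplaybreaks

\newtheorem{theorem}{Theorem}[section]
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{lemma}[theorem]{Lemma}
\theoremstyle{definition}
\newtheorem*{remark}{Remark}

\begin{document}

\title[The Floquet Formula on the Spectrum]{The Floquet Formula on the Spectrum and\\ Optimal H\"older Continuity on Regular Trees}
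\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
For Schr\"odinger operators on a regular tree of degree at least three, we extend the Floquet formula of Banks, Breuer, Garza-Vargas, Seelig and Simon to every real energy, with a H\"older rate of convergence, for every bounded invariant potential. We find the optimal exponent in terms of the degree and the size of the potential. In particular, the integrated density of states is H\"older continuous, where only log-H\"older continuity was known. No uniform H\"older bound holds if the couplings are allowed to vary.
\end{abstract}

\maketitle

\section{Introduction}\label{s1}

On $\bbZ$, the Thouless formula relates the density of states to the decay of solutions. It implies that the integrated density of states of a bounded ergodic potential is log-H\"older continuous \cite{CS}, and in general nothing better is true \cite{Cr,GK}. Banks, Breuer, Garza-Vargas, Seelig and Simon \cite{BBGSS} found a counterpart for trees, the Floquet formula, and used it at isolated eigenvalues and in spectral gaps. This paper determines how that formula behaves on the spectrum itself, for regular trees. The answer is quite different from the one on $\bbZ$.

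Let $\calT$ be a tree with couplings $a_{uv}=a_{vu}>0$ on its edges and a real potential $b$ on its vertices. The associated Jacobi matrix acts on $\ell^2(\calT)$ by
\[
(H\psi)(u)=b(u)\psi(u)+\sum_{v\sim u}a_{uv}\psi(v).
\]
We let $(\calT,a,b)$ be random, with a root $o$, and assume that the degrees, $a$ and $|b|$ are bounded by a nonrandom constant. We call $H$ \emph{invariant} if
\begin{equation}\label{mtp}
\bbE\sum_{v\sim o}f(o,v)=\bbE\sum_{v\sim o}f(v,o)
\end{equation}
for every bounded measurable $f$ that depends only on the isomorphism class of $(\calT,a,b)$ with a marked directed edge. This is unimodularity \cite{AL}. It includes the \emph{periodic} case \cite{ABS}, where $(\calT,a,b)$ is the universal cover of a finite multigraph $\calG$ with $p$ vertices and $o$ lies over a uniformly chosen vertex. It also includes the Anderson model, and any potential whose law is invariant under a group acting simply transitively on the tree. We write $\calT_d$ for the $d$-regular tree and put $K=d-1$.

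The \emph{density of states} $dk$ is the expectation of the spectral measure of $\delta_o$, and $k(E)=dk((-\infty,E))$ is the \emph{integrated density of states} (IDS). For $z\in\bbC_+$, with principal logarithms throughout, set
\[
F(z)=\int\log(t-z)\,dk(t),\qquad G_u(z)=\jap{\delta_u,(H-z)^{-1}\delta_u}.
\]
For $u\sim v$, let $m_{uv}(z)$ be the Green's function at $v$ of the half-tree that contains $v$ when the edge $uv$ is deleted. In the periodic case, $\Phi=e^{pF}$ is the \emph{Floquet function} of \cite{BBGSS}.

\begin{theorem}[Floquet formula \cite{BBGSS}]\label{T1.1}
If $H$ is periodic, then on $\bbC_+$
\[
\Phi=\prod_{\text{\rm edges }uv\text{ \rm of }\calG}\big(1-a_{uv}^2m_{uv}m_{vu}\big)^{-1}\prod_{u\in\calG}G_u^{-1},
\]
and the right side continues meromorphically through the gaps and the isolated eigenvalues of $H$.
\end{theorem}

For the Anderson model on $\calT_d$, the same paper shows that on $\bbC_+$
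\begin{equation}\label{half}
F(z)=\Big(\frac d2-1\Big)\bbE\log G_o(z)-\frac d2\,\bbE\log m(z).
\end{equation}
Here $\bbE\log m$ means $d^{-1}\bbE\sum_{v\sim o}\log m_{ov}$. Hislop and Marx \cite{HM} relate $\Rea F$ to the Lyapunov exponent of an ergodic potential on $\calT_d$, and Watanabe \cite{Wat} continues Theorem~\ref{T1.1} to all sheets of the spectral curve of a fixed periodic operator.

Less is known about the real axis. Periodic Jacobi matrices on regular trees have no eigenvalues \cite{Aom} (see also \cite{BGM}), and Salez \cite{Sal} computed the atoms of $dk$ for adjacency operators of unimodular trees. The best modulus of continuity that we know of for general potentials is a special case of a recent theorem of Bordenave, which builds on \cite{BSV}.

\begin{theorem}[Bordenave {\cite[Theorem 2]{Bor}}]\label{T1.2}
View $\calT_d$, $d$ even, as the Cayley graph of a free group. If the law of the bounded parameters $(a,b)$ is invariant under that group and $a$ is bounded away from zero, then $dk([E-\eta,E+\eta])\le C/\log(1/\eta)$ for small $\eta$.
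\end{theorem}

A bound of this order does not even imply that $F$ is continuous up to the real axis. We prove a power bound and identify the best power. For $\Delta\ge0$, let $\zeta=\zeta(\Delta)$ be the positive root of $K\zeta^2+\Delta\zeta=1$, and put
\begin{equation}\label{alpha}
\alpha(\Delta)=\min\left\{\frac12,\ \frac{2\log K}{\log K+4\log(1/\zeta)}\right\}.
\end{equation}
Thus $\alpha=1/2$ exactly when $\Delta\le K^{3/4}-K^{1/4}$, and $\alpha\sim\log K/(2\log\Delta)$ as $\Delta\to\infty$.

\begin{theorem}[Floquet formula on the spectrum]\label{T1.3}
Let $d\ge3$, and let $H$ be invariant on $\calT_d$ with $a\equiv1$. Then \eqref{half} holds, and $F$ extends continuously to $\bbC_+\cup\bbR$ with
\[
F(E)=\int\log|t-E|\,dk(t)-i\pi k(E).
\]
Let $E\in\bbR$, suppose that $\sup_v|b(v)-E|\le\Delta$ almost surely, and let $\alpha=\alpha(\Delta)$. There is $C=C(d,\Delta)$ such that, for $0<\eta\le1$,
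\begin{gather}
\Big|F(E)-\Big(\frac d2-1\Big)\bbE\log G_o(E+i\eta)+\frac d2\,\bbE\log m(E+i\eta)\Big|\le C\eta^\alpha,\label{rate}\\
dk([E-\eta,E+\eta])\le C\eta^\alpha,\label{holder}\\
\bbE\,|G_o(E+i\eta)|^{1/(1-\alpha)}\le C/\eta.\label{moment}
\end{gather}
On any interval of energies on which $\sup_v|b(v)-E|\le\Delta$, both $F$ and $k$ are H\"older continuous with exponent $\alpha$.
\end{theorem}

No independence or smoothness is required of the potential. For periodic potentials, the constant does not depend on the period. The exponent is optimal for every degree and every $\Delta>0$, even among periodic potentials.

\begin{theorem}[Optimality]\label{T1.4}
Let $d\ge3$ and $\Delta>0$. There is $c>0$ such that, for every $\eta\in(0,1]$, some periodic $H$ on $\calT_d$ with $a\equiv1$ and $b(v)\in\{0,\pm\Delta\}$ satisfies
\[
dk([-\eta,\eta])\ge c\,\eta^{\alpha(\Delta)}.
\]
For this $H$, the left side of \eqref{rate} at $E=0$ is also at least $c\,\eta^{\alpha(\Delta)}$.
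\end{theorem}

None of the three structural hypotheses in Theorem~\ref{T1.3} can be dropped. The theorem fails for $d=2$ by \cite{Cr,GK}. It fails for trees that are not regular, since $dk$ can then have atoms \cite{Aom}. Finally, it fails for couplings arbitrarily close to $1$, and for these the logarithm in Theorem~\ref{T1.2} is the right order.

\begin{theorem}[Variable couplings]\label{T1.5}
Let $d\ge3$ and $\varepsilon>0$. There is $c>0$ such that, for arbitrarily small $\eta$, some periodic $H$ on $\calT_d$ with $b\equiv0$ and $e^{-\varepsilon}\le a^2\le e^{\varepsilon}$ satisfies $dk([-\eta,\eta])\ge c/\log(1/\eta)$.
\end{theorem}

The Floquet formula is proved in \cite{BBGSS} by summing a vertex identity whose edge terms cancel. Our main step is a nonlinear vertex \emph{inequality} whose edge terms cancel in the same way. The idea of combining \eqref{mtp} with the imaginary part of the resolvent recursion is due to Salez \cite{Sal}, who used it for atoms. The relative fluxes $w_{uv}$ below are familiar from work on the Anderson model, such as \cite{ASW}.

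Section~\ref{s2} gives the Floquet formula for all invariant Jacobi matrices on trees. Section~\ref{s3} proves the vertex inequality, and Section~\ref{s4} deduces Theorem~\ref{T1.3}. Sections~\ref{s5} and~\ref{s6} prove Theorems~\ref{T1.4} and~\ref{T1.5}. Section~\ref{s7} discusses the Anderson model.

\section{The Floquet Formula}\label{s2}

In this section the tree need not be regular. The Schur complement formula (see \cite[Section 6]{ABS}) gives
\begin{equation}\label{rec}
\frac1{G_u}=b(u)-z-\sum_{v\sim u}a_{uv}^2m_{uv},\qquad \frac1{m_{vu}}=\frac1{G_u}+a_{uv}^2m_{uv}.
\end{equation}
Hence
\begin{equation}\label{Q}
Q_{uv}:=\frac1{1-a_{uv}^2m_{uv}m_{vu}}=\frac{G_u}{m_{vu}}=\frac{G_v}{m_{uv}}.
\end{equation}
For $z$ in a compact subset of $\bbC_+$, all the $G_u$ and $m_{uv}$ lie in a nonrandom compact subset of $\bbC_+$. Also $\log Q_{uv}=\log G_v-\log m_{uv}$.

\begin{theorem}\label{T2.1}
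For every invariant Jacobi matrix on a tree,
\begin{equation}\label{floq}
F(z)=\bbE\Big[\frac12\sum_{v\sim o}\log Q_{ov}(z)-\log G_o(z)\Big],\qquad z\in\bbC_+.
\end{equation}
The identity also holds at $z=E+i0$ for almost every $E\in\bbR$, with boundary values taken inside the expectation.
\end{theorem}

\begin{proof}
The first part is the computation of \cite{BBGSS}, with \eqref{mtp} in place of a finite sum. By \eqref{rec} and \eqref{Q},
\[
(\log G_u)'=G_u+\sum_{v\sim u}a_{uv}^2G_um_{uv}',\qquad (\log Q_{uv})'=a_{uv}^2\big(G_um_{uv}'+G_vm_{vu}'\big).
\]
By \eqref{mtp}, the right side of \eqref{floq} therefore has derivative $-\bbE G_o=F'$. Both sides equal $\log(-z)+o(1)$ as $z\to i\infty$, so they agree.

Let $M$ be a nonrandom bound on $\|H\|$. Each $g\in\{G_u,m_{uv}\}$ has an exponential representation \cite{AD}
\[
\log g(z)=-\log(M-z)+\int_{-M}^M\frac{q(t)\,dt}{t-z},\qquad 0\le q\le1 .
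\]
The integral belongs to $H^2(\bbC_+)$, with norm bounded in terms of $M$. So $\log g(E+i\eta)$ converges as $\eta\downarrow0$ in $L^2$ of the product of the probability measure with Lebesgue measure on any bounded interval. This gives the second part.
\end{proof}

For periodic $H$, \eqref{floq} is the formula of Theorem~\ref{T1.1}. On $\calT_d$ it is \eqref{half}, because $\bbE\sum_{v\sim o}\log G_v=d\,\bbE\log G_o$ by \eqref{mtp}.

We record a special case for use in the examples. If $b\equiv0$ and $z=i\eta$, all Green's and $m$-functions are purely imaginary, since trees are bipartite. Write $G_u=ig_u$ and $x_{uv}=1-Q_{uv}\in(0,1)$. Then \eqref{rec} and \eqref{Q} give Aomoto's equations \cite{Aom}
\begin{equation}\label{aom}
\eta g_u+\sum_{v\sim u}x_{uv}=1,\qquad x_{uv}(1-x_{uv})=a_{uv}^2g_ug_v .
\end{equation}

\section{A Vertex Inequality}\label{s3}

Now let $\calT=\calT_d$ with $d\ge3$, let $a\equiv1$, and fix $z=E+i\eta\in\bbC_+$. This section is deterministic. Define
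\[
S_u=\eta+\sum_{v\sim u}\Ima m_{uv},\qquad w_{uv}=\frac{\Ima m_{uv}}{S_u},\qquad n_{uv}=\Big(\frac{w_{uv}}{1-w_{uv}}\Big)^{1/2}.
\]
For $0<\beta\le1$, put
\[
\gamma=1+\frac\beta2,\qquad \lambda=K^{-\gamma},\qquad \xi=\lambda^{1/(2\beta)},\qquad \phi(s,t)=s^\gamma(s+t)^{\beta-\gamma}.
\]
The function $\phi$ is homogeneous of degree $\beta$, and $\phi(s,t)\le s^\beta$. To each directed edge we assign
\begin{equation}\label{J}
J_{uv}=\max\Big\{\lambda|G_u|^\beta\phi(1/n_{uv},n_{uv}),\ |G_v|^\beta\phi(n_{vu},1/n_{vu})\Big\}.
\end{equation}

\begin{proposition}\label{P3.1}
Suppose that $|b(u)-z|\le D$ and $D+K\xi\le1/\xi$. Then
\begin{equation}\label{local}
\sum_{v\sim u}(J_{uv}-J_{vu})\ge\lambda\,\eta\,|G_u|^{1+\beta}-C,
\end{equation}
where $C$ depends only on $d$ and on a positive lower bound for $\beta$.
\end{proposition}

All constants in this section have that dependence; note that $D\le1/\xi$. We first express both sides through data at $u$. Let $v_1,\dots,v_d$ be the neighbors of $u$, and set
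\begin{gather*}
R=|G_u|,\qquad w_i=w_{uv_i},\qquad n_i=n_{uv_i},\qquad w_0=\eta/S_u=1-\sum_{i=1}^dw_i,\\
\mu_i=|m_{uv_i}|,\qquad \nu_i=1/|m_{v_iu}|,\qquad U_i=\mu_i^2/n_i,\qquad V_i=\nu_i^2n_i .
\end{gather*}
Indices $i,j$ run from $1$ to $d$. Since $S_u=-\Ima(1/G_u)$, we have $w_0\ge\eta R$. From \eqref{rec} and from $w_i+w_j\le1$,
\begin{equation}\label{constraints}
\nu_i\le D+\sum_{j\ne i}\mu_j,\qquad |\mu_i-\nu_i|\le\frac1R,\qquad n_in_j\le1\quad(i\ne j).
\end{equation}

The imaginary part of \eqref{rec} reads $S_u-\Ima m_{uv}=\Ima m_{vu}/|m_{vu}|^2$. So $n_{uv}^2=|m_{vu}|^2\Ima m_{uv}/\Ima m_{vu}$, and hence $n_{uv}n_{vu}=|m_{uv}m_{vu}|$. By \eqref{Q}, $|G_{v_i}|=R\mu_i\nu_i$. Together these give $|G_{v_i}|n_{v_iu}=RU_i$ and $|G_{v_i}|/n_{v_iu}=RV_i$. Therefore
\begin{align*}
J_i^+&:=R^{-\beta}J_{uv_i}=\max\{\lambda\phi(1/n_i,n_i),\ \phi(U_i,V_i)\},\\
J_i^-&:=R^{-\beta}J_{v_iu}=\max\{\phi(n_i,1/n_i),\ \lambda\phi(V_i,U_i)\}.
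\end{align*}
It thus suffices to prove
\begin{equation}\label{goal}
\Sigma:=\sum_i(J_i^+-J_i^-)\ge\lambda w_0-CR^{-\beta}.
\end{equation}

We will use the identities
\begin{equation}\label{phin}
\phi(1/n_i,n_i)=(1-w_i)w_i^{-\beta/2},\qquad \phi(n_i,1/n_i)=w_i(1-w_i)^{-\beta/2}.
\end{equation}
We will also use that any function $\psi(s,t)=(s+t)^\beta g\big(s/(s+t)\big)$ with $g\in C^1[0,1]$, and in particular $\phi$, satisfies
\begin{equation}\label{hol}
|\psi(s,t)-\psi(s',t')|\le C\|g\|_{C^1}\big(|s-s'|^\beta+|t-t'|^\beta\big)
\end{equation}
on the closed quadrant. Indeed, its partial derivatives are $O((s+t)^{\beta-1})$.

The proof of \eqref{goal} rests on two lemmas. The first is adapted to a vertex in the support of an approximate eigenfunction, and is where the exponent is decided. The second is adapted to a vertex on the boundary of the support.

\begin{lemma}\label{L3.2}
Let
\[
A_i=w_i^{-\beta/2}\max\{\lambda,\mu_i^{2\beta}\},\qquad A_i'=(1-w_i)^{-\beta/2}\max\{1,\lambda\nu_i^{2\beta}\}.
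\]
Then $\sum_i\big[(1-w_i)A_i-w_iA_i'\big]\ge\lambda w_0$.
\end{lemma}

\begin{proof}
Let $r=2\beta/\gamma$, so that $\xi^r=1/K$. Fix $i$, and put
\[
s_j=\max\{1,\mu_j/\xi\},\qquad s=1+\xi^2\sum_{j\ne i}(s_j-1).
\]
Since $\xi D\le1-K\xi^2$, \eqref{constraints} gives $\max\{1,\xi\nu_i\}\le s$. We claim that
\begin{equation}\label{bell}
s^r\le\frac1K\sum_{j\ne i}s_j^r .
\end{equation}
As $K\xi^2\le1$, $s$ is at most the mean of the $s_j$, which settles the case $r\ge1$. If $r<1$, note that equality holds when all $s_j=1$. Moreover $s\ge\xi^2s_j$, so
\[
\frac{\partial s^r}{\partial s_j}=r\xi^2s^{r-1}\le r\xi^{2r}s_j^{r-1}\le\frac rK\,s_j^{r-1}.
\]
This proves \eqref{bell}.

Now $s_j^r/K=A_j^{1/\gamma}w_j^{\beta/(2\gamma)}$. H\"older's inequality and $\sum_{j\ne i}w_j\le1-w_i$ turn \eqref{bell} into $s^{2\beta}\le(1-w_i)^{\beta/2}\sum_{j\ne i}A_j$. Thus $A_i'\le\sum_{j\ne i}A_j$, and the sum in the lemma is at least
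\[
\sum_jA_j\Big(1-w_j-\sum_{i\ne j}w_i\Big)=w_0\sum_jA_j\ge\lambda w_0.\qedhere
\]
\end{proof}

\begin{lemma}\label{L3.3}
Let $0\le\tilde\nu_i\le\sum_{j\ne i}\mu_j$, and put $\tilde V_i=\tilde\nu_i^2n_i$ and $\tilde X_i=U_i+\tilde V_i$. Then
\[
\sum_i\tilde X_i^\beta\Big(\frac{U_i}{\tilde X_i}-\frac1d\Big)\ge0 .
\]
\end{lemma}

\begin{proof}
First let $\pi_1,\dots,\pi_d$ be any positive numbers with sum at most $1$. Put $\hat n_i=(\pi_i/(1-\pi_i))^{1/2}$ and $\omega_i=(w_i\pi_i)^{1/2}$. By Cauchy--Schwarz,
\[
\sum_{j\ne i}\omega_j\le\big((1-w_i)(1-\pi_i)\big)^{1/2}=\frac{\omega_i}{n_i\hat n_i}.
\]
A second application gives $\tilde\nu_i^2n_i\hat n_i\le\omega_i\sum_{j\ne i}\mu_j^2/\omega_j$. Summing over $i$ and using the last display again, we get $\sum_i\tilde V_i\hat n_i\le\sum_jU_j/\hat n_j$. Equivalently,
\begin{equation}\label{master}
\sum_i\frac{U_i-\pi_i\tilde X_i}{\sqrt{\pi_i(1-\pi_i)}}\ge0 .
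\end{equation}

For $\sigma>0$, now take $\pi_i=(U_i+\sigma)/(\tilde X_i+d\sigma)$, so that $U_i-\pi_i\tilde X_i=\sigma(d\pi_i-1)$. We claim that $\sum_i\pi_i\ge1$. Suppose not. Then \eqref{master} applies. Since $\pi_i+\pi_j<1$ for $i\ne j$, the numbers $\pi_i(1-\pi_i)$ are ordered in the same way as the $\pi_i$. Chebyshev's sum inequality gives
\[
\sum_i\frac{d\pi_i-1}{\sqrt{\pi_i(1-\pi_i)}}\le\Big(\sum_i\pi_i-1\Big)\sum_i\frac1{\sqrt{\pi_i(1-\pi_i)}}<0,
\]
which contradicts \eqref{master}. The claim can be rewritten as
\[
\sum_i\frac{\tilde X_i}{\tilde X_i+d\sigma}\Big(\frac{U_i}{\tilde X_i}-\frac1d\Big)\ge0 .
\]
For $\beta<1$, integrate this against $\sigma^{\beta-1}d\sigma$ over $(0,\infty)$. The case $\beta=1$ follows by continuity.
\end{proof}

\begin{proof}[Proof of Proposition~\ref{P3.1}]
Put
\[
\theta=\max_i\min\{n_i,1/n_i\}\le1,\qquad L=\max\{1,\mu_1,\dots,\mu_d\}.
\]
The last inequality in \eqref{constraints} shows that $n_i\le1/\theta$ for all $i$. Let $\Lambda\ge1$ be a constant, to be chosen at the end.

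\medskip
\emph{Case 1: $\theta L\le\Lambda$.} Let $\delta_i=|\mu_i^2-\nu_i^2|$. By \eqref{constraints}, $\delta_i\le CL/R$. We claim that
\begin{equation}\label{comp}
\big|\phi(U_i,V_i)-\mu_i^{2\beta}\phi(1/n_i,n_i)\big|\le C(\theta\delta_i)^\beta .
\end{equation}
If $n_i\le1$, replace $V_i$ by $\mu_i^2n_i$ and use \eqref{hol}. If $n_i>1$, replace $U_i$ by $\nu_i^2/n_i$, use \eqref{hol}, and note that $|\mu_i^{2\beta}-\nu_i^{2\beta}|\,\phi(1/n_i,n_i)\le(\delta_i/n_i)^\beta$. This proves \eqref{comp}. Exchanging $(\mu_i,n_i)$ with $(\nu_i,1/n_i)$ gives the same bound for $|\phi(V_i,U_i)-\nu_i^{2\beta}\phi(n_i,1/n_i)|$.

By \eqref{phin}, it follows that $J_i^+$ and $J_i^-$ differ from $(1-w_i)A_i$ and $w_iA_i'$, respectively, by at most $C(\Lambda/R)^\beta$. Lemma~\ref{L3.2} now gives \eqref{goal}.

\medskip
\emph{Case 2: $\theta L>\Lambda$.} Then $L=\max_i\mu_i>\Lambda$ and $n_i\le L$ for all $i$, so $\phi(n_i,1/n_i)\le L^\beta$. With $X_i=U_i+V_i$ and $\rho_i=U_i/X_i$, we get
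\[
\Sigma\ge\sum_iX_i^\beta f(\rho_i)-dL^\beta,\qquad f(\rho)=\rho^\gamma-\lambda(1-\rho)^\gamma .
\]
We have $f(1/d)=0$ and $f'(1/d)=\gamma d^{2-\gamma}/K>0$. Write
\[
f(\rho)=f'(1/d)(\rho-1/d)+h(\rho).
\]
The second derivative $h''=f''$ changes sign once, from positive to negative, at a point larger than $1/2$. Also $h(1)=1-(1+\beta/2)d^{-\beta/2}>0$, because $d>e$. Hence $h>0$ on $[0,1]\setminus\{1/d\}$. By compactness, $h\ge c>0$ on $[0,1/(2d)]\cup[2/5,1]$.

By \eqref{constraints}, Lemma~\ref{L3.3} applies with $\tilde\nu_i=(\nu_i-D)_+$, and $0\le V_i-\tilde V_i\le2D\nu_in_i$. Using \eqref{hol} to pass from $\tilde V_i$ to $V_i$, we obtain
\[
\Sigma\ge\sum_i\big[h(\rho_i)X_i^\beta-C(\nu_in_i)^\beta\big]-dL^\beta .
\]
If $\rho_i\ge1/(2d)$, then $V_i\le2dU_i$, so $\nu_in_i\le\sqrt{2d}\,L$. If $\rho_i<1/(2d)$, then $\nu_in_i=(V_in_i)^{1/2}\le(X_iL)^{1/2}$, so $C(\nu_in_i)^\beta\le h(\rho_i)X_i^\beta+C'L^\beta$. Therefore
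\begin{equation}\label{slack}
\Sigma\ge c\sum_{i:\ \rho_i\ge2/5}X_i^\beta-C_1L^\beta,
\end{equation}
where $c$ and $C_1$ do not depend on $\Lambda$.

If $1/R\ge L/(10K)$, then $\Sigma-\lambda w_0\ge-(C_1+1)L^\beta\ge-CR^{-\beta}$, as required.

Suppose instead that $1/R<L/(10K)$, and take $\Lambda\ge3D$. Choose $l$ with $\mu_l=L$. By \eqref{constraints}, $\nu_l\ge19L/20$, and so $\sum_{j\ne l}\mu_j\ge L/2$. Hence at least two indices $j$ satisfy $\mu_j\ge L/(2K)$, and one of them has $n_j\le1$. For that index $\nu_j\le1.2\,\mu_j$, so
\[
\rho_j=\frac1{1+\nu_j^2n_j^2/\mu_j^2}>\frac25,\qquad X_j\ge U_j\ge\Big(\frac L{2K}\Big)^2 .
\]
Now \eqref{slack} gives $\Sigma\ge c'L^{2\beta}-C_1L^\beta$. We fix $\Lambda$ so large that this is at least $1$ for all $L>\Lambda$. Since $\lambda w_0\le1$, \eqref{goal} follows.
\end{proof}

\section{The Formula on the Spectrum}\label{s4}

We now prove Theorem~\ref{T1.3}. Formula \eqref{half} was established in Section~\ref{s2}. Let $z=E+i\eta$ with $0<\eta\le1$, and put
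\[
D=\Delta+\eta,\qquad \beta=\frac{\alpha(D)}{1-\alpha(D)}\in(0,1].
\]
Then $\xi=K^{1/4-1/(2\alpha(D))}$, and \eqref{alpha} shows that $\xi\le\zeta(D)$. Hence $D+K\xi\le1/\xi$. Also $|b(u)-z|\le D$, and $\beta$ is bounded below in terms of $d$ and $\Delta$. So Proposition~\ref{P3.1} applies at the root.

For fixed $z$, the $w_{uv}$ are bounded away from $0$ and $1$, so $J$ is bounded. By \eqref{mtp}, the left side of \eqref{local} has expectation zero. Therefore
\[
\eta\,\bbE|G_o(z)|^{1+\beta}\le C .
\]
The function $\alpha(\cdot)$ is locally Lipschitz and nonincreasing, so $0\le(1-\alpha)^{-1}-(1+\beta)\le C\eta$. Since $|G_o|\le1/\eta$ and $\eta^{-C\eta}$ is bounded, we obtain \eqref{moment}. Jensen's inequality then gives
\begin{equation}\label{der}
|F'(E+i\eta)|\le\bbE|G_o(E+i\eta)|\le C\eta^{\alpha-1}.
\end{equation}
This implies \eqref{holder}, because $dk([E-\eta,E+\eta])\le2\eta\Ima\bbE G_o(E+i\eta)$.

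Integrating \eqref{der} in $\eta$ shows that $F(E)=\lim_{\eta\downarrow0}F(E+i\eta)$ exists, with $|F(E)-F(E+i\eta)|\le C\eta^\alpha$. By \eqref{half}, this is \eqref{rate}. The stated value of $F(E)$ follows from monotone convergence for the real part, and from the absence of atoms for the imaginary part.

The convergence is uniform on bounded intervals, since one $\Delta$ serves for the whole interval. So $F$ is continuous on $\bbC_+\cup\bbR$. Finally, let $E$ and $E'$ lie in an interval as in the theorem, with $\eta=|E-E'|\le1$. Integrating \eqref{der} along the segments joining $E$, $E+i\eta$, $E'+i\eta$ and $E'$ gives $|F(E)-F(E')|\le C\eta^\alpha$. The same bound holds for $k=-\pi^{-1}\Ima F$. \qed

\section{Optimality of the Exponent}\label{s5}

This section proves Theorem~\ref{T1.4}. Its last assertion follows from the first, since
\[
\Rea\big(F(i\eta)-F(0)\big)=\frac12\int\log\Big(1+\frac{\eta^2}{t^2}\Big)dk(t)\ge\frac{\log2}2\,dk([-\eta,\eta]).
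\]
Let $A$ be the adjacency operator of $\calT_d$. Its spectral measure $\mu_A$ is absolutely continuous, with a density that is continuous and positive near $0$ \cite{Kes}.

The exponent $1/2$ comes from period two. Let $b=0$ on one side of the bipartition of $\calT_d$ and $b=\Delta$ on the other. Then $(H-\Delta/2)^2=A^2+\Delta^2/4$, and $dk$ is symmetric about $\Delta/2$. So
\[
dk([-\eta,0])=\tfrac12\,\mu_A\{x:x^2\le\Delta\eta+\eta^2\}\ge c\,\eta^{1/2}.
\]

For the other term in \eqref{alpha}, we construct for each large even $\ell$ a periodic $H$ with
\begin{equation}\label{target}
dk([-t_\ell,t_\ell])\ge cK^{-\ell},\qquad t_\ell=CK^{-\ell/2}\zeta^{2\ell}.
\end{equation}
Here and below, constants depend only on $d$ and $\Delta$. This suffices: the sequence $t_\ell$ is geometric, and $K^{-\ell}$ is a constant times $t_\ell$ raised to the second term in \eqref{alpha}. The example has a core that carries spread-out zero modes, and a barrier through which they interact weakly.

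\medskip
\emph{The graph.} The \emph{core} has layers $\calC_0,\dots,\calC_{\ell+1}$, with $|\calC_0|=d$, and potential $0$. Each vertex of $\calC_0$ has $d-2$ edges to $\calC_1$. For $1\le j\le\ell$, each vertex of $\calC_j$ has one edge to $\calC_{j-1}$ and $K$ edges to $\calC_{j+1}$. Each vertex of $\calC_{\ell+1}$ has $d$ edges to $\calC_\ell$. Thus
\[
|\calC_j|=d(d-2)K^{j-1}\quad(1\le j\le\ell),\qquad |\calC_{\ell+1}|=(d-2)K^\ell .
\]
Let $\calE$ and $\calO$ be the unions of the even and of the odd layers. Counting edges gives $|\calE|-|\calO|=2$.

The \emph{barrier} $\calB$ has layers $\calB_1^\pm,\dots,\calB_\ell^\pm$, with potential $\pm(-1)^j\Delta$ on $\calB_j^\pm$. Each vertex of $\calC_0$ has one edge to $\calB_1^+$ and one to $\calB_1^-$. Each vertex of $\calB_j^\pm$ has one edge to the preceding layer and $K$ edges to the next, where the layer before $\calB_1^\pm$ is $\calC_0$ and the layer after $\calB_\ell^\pm$ is $\calB_\ell^\mp$. We join $\calB_\ell^+$ to $\calB_\ell^-$ by a connected $K$-regular bipartite graph.

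The result is a connected $d$-regular multigraph $\calG$ with $p\le CK^\ell$ vertices. We use the same letters for the preimages of these sets in $\calT_d$, but $|\cdot|$ always counts vertices of $\calG$. On $\ell^2(\calE\cup\calO)\oplus\ell^2(\calB)$,
\[
H=\begin{pmatrix}A_\calC&\Theta^*\\ \Theta&H_\calB\end{pmatrix}.
\]

For an operator $T$ commuting with the deck transformations, let $\Tr T$ be the sum of its diagonal entries over a fundamental domain. For a closed deck-invariant subspace, let $\dim$ be the trace of its projection. We use the standard properties of this von Neumann dimension \cite[Section 1.1]{Luck}. It is additive on orthogonal sums, it is preserved by bounded invertible operators that commute with the deck transformations, and $\dim(\calL\cap\calL')\ge\dim\calL+\dim\calL'-p$.

\begin{lemma}\label{L5.1}
The kernel $\calN$ of $A_\calC$ lies in $\ell^2(\calE)$ and has dimension $2$. If $\Pi$ and $\chi$ are the projections onto $\calN$ and $\ell^2(\calC_0)$, then $\Tr(\Pi\chi\Pi)\le CK^{-\ell}$.
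\end{lemma}

\begin{proof}
The kernel splits into parts supported on $\calE$ and on $\calO$. All neighbors of a vertex in $\calO$ lie in the core. So a kernel element supported on $\calO$ is in the kernel of $A$, and hence is zero.

Apply \eqref{aom} to $A_\calC$. By symmetry, $g_u$ has a common value $g_j$ on $\calC_j$, and $x_{uv}$ has a common value on the edges from $\calC_j$ to $\calC_{j+1}$. As $\eta\downarrow0$, $\eta g_j$ tends to the diagonal entry $P_j$ of $\Pi$, which vanishes for odd $j$. By \eqref{aom}, the edge values have limits $x_j$, with
\[
P_0+(d-2)x_0=1,\qquad P_j+x_{j-1}+Kx_j=1\quad(1\le j\le\ell),\qquad dx_\ell=1 .
\]
Solving these equations from $j=0$ onward gives
\[
(-1)^j(d-2)K^j(dx_j-1)=2-\sum_{i\le j}|\calC_i|P_i\qquad(0\le j\le\ell).
\]
At $j=\ell$ this says that $\dim\calN=2$. So the right side always lies in $[0,2]$. It follows that $dx_j\le1$ for odd $j$, and that $1\le dx_j\le1+2K^{-j}$ for even $j$.

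Let $j\le\ell-2$ be even, and suppose that $P_j>0$. Then $x_j<1$, and $x_{j+1}=(1-x_j)/K>0$. The second equation in \eqref{aom} gives
\[
\frac{P_{j+2}}{P_j}=\frac{x_{j+1}(1-x_{j+1})}{x_j(1-x_j)}=\frac{1-x_{j+1}}{Kx_j}\ge\frac1{dx_j}\ge\frac1{1+2K^{-j}} .
\]
Hence $P_0\le CP_\ell\le2C/|\calC_\ell|$. Finally, $\Tr(\Pi\chi\Pi)=dP_0$.
\end{proof}

\begin{lemma}\label{L5.2}
The operator $H_\calB$ is invertible. The operator $W=\Theta^*H_\calB^{-1}\Theta$ satisfies $W=\chi W\chi$ and, for large $\ell$, $\Tr W^2\le CK^\ell\zeta^{4\ell}$.
\end{lemma}

\begin{proof}
Adjacent barrier vertices have opposite potentials. So on any subforest of the barrier, with adjacency operator $A'$, we have $(A'+b)^2=A'^2+\Delta^2$. Thus $A'+b$ is invertible, with
\begin{equation}\label{sign}
\jap{\delta_v,(A'+b)^{-1}\delta_v}=b(v)\jap{\delta_v,(A'^2+\Delta^2)^{-1}\delta_v}.
\end{equation}
That $W=\chi W\chi$ is clear. The two barrier neighbors of a vertex of $\calC_0$ lie in different components of the barrier, and these rooted components are isomorphic with opposite potentials. By \eqref{sign}, the diagonal of $W$ vanishes.

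Two distinct vertices of $\calC_0$ are joined by at most one path through the barrier. Put $\calB_1=\calB_1^+\cup\calB_1^-$. It is therefore enough to show that
\begin{equation}\label{hs}
\sum_{r'\in\calB_1,\ r'\ne r}|H_\calB^{-1}(r,r')|^2\le CK^\ell\zeta^{4\ell}\qquad(r\in\calB_1).
\end{equation}
For a directed barrier edge $e$, let $\mu_e$ be the modulus of its $m$-function for $H_\calB$ at $z=0$. The product formula for Green's functions on a tree gives $|H_\calB^{-1}(r,r')|\le\Delta^{-1}\prod\mu_e$, with the product over the path from $r$ to $r'$.

By \eqref{rec} and \eqref{sign}, $\mu_e=(\Delta+\sum\mu_{e'})^{-1}$, where $e'$ runs over the forward continuations of $e$. There are $K$ of them unless $e$ ends in $\calB_1$. All the $\mu_e$ lie in $[(\Delta+K/\Delta)^{-1},\Delta^{-1}]$, and so does $\zeta=(\Delta+K\zeta)^{-1}$. On this range the recursion contracts the supremum distance between logarithms by the factor $\vartheta=K/(K+\Delta^2)<1$. Hence
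\[
|\log(\mu_e/\zeta)|\le C\vartheta^{\,i}\qquad\text{if $e$ ends in }\calB_i^\pm .
\]

A path from $r$ to $r'$ has some length $j\ge2\ell-1$. Its first $\ell-1$ steps lead to layer $\ell$, and its last $\ell-1$ steps lead from layer $\ell$ straight back to layer $1$. So there are at most $K^{j-\ell+1}$ such paths of length $j$. These two end pieces contribute $O(1)$ to $\sum|\log(\mu_e/\zeta)|$.

The rest of the path consists of steps between $\calB_\ell^+$ and $\calB_\ell^-$, each contributing $O(\vartheta^\ell)$, and of excursions from layer $\ell$ to some layer $i<\ell$ and back. Such an excursion has length $2(\ell-i)$ and contributes $O(\vartheta^i)$. Since $\max_{i<\ell}\vartheta^i/(\ell-i)\to0$, we get
\[
\prod\mu_e\le C\zeta^je^{\epsilon_\ell(j-2\ell+2)},\qquad \epsilon_\ell\to0\text{ as }\ell\to\infty .
\]
As $K\zeta^2<1$, summing the squares over all paths gives \eqref{hs} for large $\ell$.
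\end{proof}

\emph{Counting states.} Apply Markov's inequality to the traces in the two lemmas. For $C_2$ large, the spectral subspaces on which $\Pi\chi\Pi>C_2K^{-\ell}$ and on which $|W|>C_2K^{\ell/2}\zeta^{2\ell}$ each have dimension at most $1/4$. Let $\calN'$ be the part of $\calN$ orthogonal to both. Then $\dim\calN'\ge3/2$, and for $f\in\calN'$
\[
|\jap{f,Wf}|\le C_2K^{\ell/2}\zeta^{2\ell}\|\chi f\|^2\le t\|f\|^2,\qquad t=C_2^2K^{-\ell/2}\zeta^{2\ell}.
\]
The bound $|\jap{f,Wf}|\le t\|f\|^2$ persists on $\calN'\oplus\ell^2(\calO)$, and the quadratic form of $A_\calC$ vanishes there. For $f$ in this space and $g\in\ell^2(\calB)$, the vector $\psi=f\oplus(g-H_\calB^{-1}\Theta f)$ satisfies
\[
\jap{\psi,H\psi}=-\jap{f,Wf}+\jap{g,H_\calB g}.
\]
Let $\calL_-$ and $\calL_+$ be the negative and positive spectral subspaces of $H_\calB$. If $g\in\calL_-$, then $\jap{\psi,H\psi}\le t\|\psi\|^2$. These $\psi$ thus form a subspace that meets the spectral subspace of $H$ for $(t,\infty)$ trivially. Arguing in the same way with $\calL_+$, we obtain
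\[
p\,dk((-\infty,t])\ge\tfrac32+|\calO|+\dim\calL_-,\qquad p\,dk([-t,\infty))\ge\tfrac32+|\calO|+\dim\calL_+ .
\]
Add these and subtract $p=|\calE|+|\calO|+|\calB|$. The result is
\[
p\,dk([-t,t])\ge3+|\calO|-|\calE|=1 .
\]
Since $p\le CK^\ell$, this proves \eqref{target} and Theorem~\ref{T1.4}. \qed

\section{Variable Couplings}\label{s6}

The example for Theorem~\ref{T1.5} is modeled on the domain walls of the Su--Schrieffer--Heeger chain \cite{SSH}. Let $L$ be even, and let $\calG$ have vertex set $\bbZ/2L\bbZ$. For $0\le i<L$, join $2i$ to $2i+1$ by one edge with coupling $a_i$, and join $2i+1$ to $2i+2$ by $K$ edges with coupling $1$. Take $a_i^2=e^{\varepsilon}$ for $i<L/2$ and $a_i^2=e^{-\varepsilon}$ otherwise. Let $b\equiv0$ and $\eta=e^{-\varepsilon L/10}$.

In \eqref{aom}, let $x_i$ and $x_i'$ be the values on the two kinds of edge, and put $\delta=\sum_j\eta g_j$. Then
\[
\eta g_{2i+1}+x_i+Kx_i'=1=\eta g_{2i+2}+Kx_i'+x_{i+1},\qquad a_i^2\,\frac{g_{2i}}{g_{2i+2}}=\frac{x_i(1-x_i)}{x_i'(1-x_i')}.
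\]
In particular, $|x_i-x_0|\le\delta$ for all $i$. The function $K^2x/(K-1+x)$ is increasing and equals $1$ at $x=1/d$. Suppose that $\delta$ is small. If $x_0\ge1/d$, then for all $i$
\[
a_i^2\,\frac{g_{2i}}{g_{2i+2}}\ge\frac{K^2x_i}{K-1+x_i+\delta}\ge1-C\delta .
\]
If $x_0<1/d$, then for all $i$
\[
a_i^2\,\frac{g_{2i}}{g_{2i+2}}\le\frac{1-x_i}{1-x_i-\delta}\cdot\frac{K^2x_i}{K-1+x_i}\le1+C\delta .
\]
So there is $\delta_0=\delta_0(d,\varepsilon)>0$ with the following property. If $\delta\le\delta_0$, then on one half of the cycle the ratios $g_{2i}/g_{2i+2}$ are all at least $e^{\varepsilon/2}$, or all at most $e^{-\varepsilon/2}$. This forces $\max g/\min g\ge e^{\varepsilon L/4}$.

On the other hand, \eqref{rec} gives $c\eta\le g_j\le1/\eta$, so $\max g/\min g\le Ce^{\varepsilon L/5}$. Hence $\delta>\delta_0$ for large $L$, and
\[
\frac{\delta_0}{2L}<\int\frac{\eta^2}{t^2+\eta^2}\,dk(t)\le dk([-\sqrt\eta,\sqrt\eta])+\eta .
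\]
Since $L=20\varepsilon^{-1}\log(1/\sqrt\eta)$, Theorem~\ref{T1.5} follows. \qed

\section{Anderson Model on a Tree}\label{s7}

Let $d\ge3$ and $a\equiv1$, and let the $b(v)$ be independent with a common law supported in $[-M,M]$. The spectrum lies in $[-M-2\sqrt K,M+2\sqrt K]$. By Theorem~\ref{T1.3}, the IDS is H\"older continuous on all of $\bbR$ with exponent $\alpha(2M+2\sqrt K)$, and the Floquet formula holds at every real energy in the sense of \eqref{rate}. The exponent is $1/2$ whenever $2M\le K^{3/4}-2K^{1/2}-K^{1/4}$.

Wegner's estimate \cite{Weg} gives more when the law has a bounded density, but it does not apply to laws with atoms. The present bound covers the Bernoulli law at every coupling strength. For that model we know of no earlier modulus better than Theorem~\ref{T1.2}.

\begin{remark}
Three questions are not settled here. The exponent is optimal among invariant potentials, but we do not claim that it is optimal among independent ones. Independent random couplings, which \cite{BBGSS} allows in \eqref{half}, are covered by Theorem~\ref{T2.1} but not by Theorem~\ref{T1.3}. Finally, we prove continuity on the real axis for the combination in \eqref{half}, and not for its two terms separately.
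\end{remark}

\end{document}
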